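# ON THE EXPONENT IN THE OPERATOR SPACE UMD PROPERTY

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that the operator space UMD property depends on its exponent, which answers a question of G. Pisier. For any two distinct $p,q\in(1,\infty)$ there is a separable operator space which is $\mathrm{OUMD}_p$ and is not $\mathrm{OUMD}_q$. The proof compares two estimates for Schur multipliers whose symbols have fewer than $m$ jumps in each row. If $\mathrm{OUMD}_p$ implied $\mathrm{OUMD}_q$ for some $q>p$, a weighted estimate would bound certain of these multipliers by*
$$C\,m^{1-\frac1{2p}+\frac1{2q}}.$$
*Using conditional bases of Hilbert space, we show that no exponent smaller than $1$ serves for all $\mathrm{OUMD}_p$ spaces.*

## 0. Introduction

The UMD property of a Banach space $X$ is defined by an inequality in $L_p(X)$, and it is classical that the choice of $p\in(1,\infty)$ does not matter (see [P2]). We study the same question for the operator space version of the property, introduced in [P1], Chapter 4.

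For an operator space $E$, let $S_p[E]$ and $L_p(\mathcal M;E)$ be the vector-valued Schatten class and non-commutative $L_p$-space of [P1]. Here $\mathcal M$ is a hyperfinite von Neumann algebra with a faithful normal tracial state.

**Definition 0.1 ([P1]).** *Let $1<p<\infty$. An operator space $E$ is $\mathrm{OUMD}_p$ if there is a constant $C$ such that*
$$\Big\|\sum_k\varepsilon_kd_k\Big\|_{L_p(\mathcal M;E)}\le C\Big\|\sum_kd_k\Big\|_{L_p(\mathcal M;E)}$$
*for every such $\mathcal M$, every filtration of $\mathcal M$, every finite martingale difference sequence $(d_k)$ and all signs $\varepsilon_k$.*

The following question goes back to [P1].

*I. Is the property $\mathrm{OUMD}_p$ independent of $p$?*

The scalars are $\mathrm{OUMD}_p$ for all $p$, by the theorem of Pisier and Xu [PX]. The closest earlier work is that of Musat [Mu] on non-commutative $L_q$-spaces and of Qiu [Q] on the column space. Both papers record question I as open. The recent theorem of Huang and Sukochev [HS] on symmetric operator spaces concerns the Banach space property.

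We work with the projection $T$ onto the upper triangular matrices. Let $t_p(E)\le\infty$ be its norm on $S_p[E]$. The next statement is essentially known, and we include a proof in Section 3.

**Proposition 0.2 (cf. [Mu], [NR], [Q]).** *For $1<p<\infty$ the following are equivalent: (a) $E$ is $\mathrm{OUMD}_p$; (b) the Banach space $S_p[E]$ is UMD; (c) $t_p(E)<\infty$.*

To relate two exponents we use an idea from the work of Carey, Phillips and Sukochev on $p$-summable Fredholm modules ([CPS], Proposition 2.1). A weight which commutes with the projections defining a Schur multiplier passes through that multiplier, and the weight can then account for the difference between two norms. In [CPS] the weight is $(1+D^2)^{-1/2}$, and the norms are those of $L_p$ and $L_\infty$. Here the weights come from a factorization of the matrix under study, and the norms are those of $S_p[E]$ and $S_q[E]$.

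We apply this idea to the following multipliers. Write $[n]=\{1,\dots,n\}$ and let $m$ be a multiple of $4$. Let $A_N$ be the set of non-decreasing functions $a:[N]\to[m]$. We call $A_N\times[N]$ the *grid of size $N$*, with rows $a$ and columns $t$. For $\varphi:[m]\to\mathbb C$ and an $E$-valued matrix $x$ on this grid, put
$$(M_\varphi x)(a,t)=\varphi(a(t))\,x(a,t).$$
Let $\|\varphi\|_{p,K}$ be the supremum of the norms of $M_\varphi$ on $S_p[E]$, taken over all $N$ and all $E$ with $t_p(E)\le K$. Each jump of $\varphi$ contributes one triangular truncation, so $\|\varphi\|_{p,K}\le2Km\max|\varphi|$.

*II. Can the exponent $1$ of $m$ in this bound be lowered by an amount independent of $K$?*

Put $\Lambda_m=\{\zeta\in\mathbb C:\zeta^m=1,\ \operatorname{Re}\zeta\le0\}$ and $\chi_\zeta(i)=\zeta^i$. Our main theorem connects the two questions and answers the second.

**Theorem 0.3.** *(i) Let $1<p<q<\infty$ and $\kappa=\frac1{2p}-\frac1{2q}$. Suppose that $t_q(E)\le C$ for every $E$ with $t_p(E)\le K$. Then for every $m$ there is $\zeta\in\Lambda_m$ such that*
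$$\|\chi_\zeta\|_{p,K}\le16\,C\,m^{1-\kappa}.$$

*(ii) Let $1<p<\infty$ and $0<s<1$. There are $K$ and $c>0$, depending only on $p$ and $s$, such that*
$$\|\chi_\zeta\|_{p,K}\ge c\,m^s\qquad\text{for all $m$ and all }\zeta\in\Lambda_m.$$

It follows that question I has a negative answer for every pair of exponents.

**Corollary 0.4.** *If $p,q\in(1,\infty)$ and $p\ne q$, then there is a separable operator space which is $\mathrm{OUMD}_p$ and is not $\mathrm{OUMD}_q$.*

The proof of (ii) borrows from several sources. Separation in a cone of norms is in the spirit of [P4] and [dS]. Our use of Ramsey's theorem follows the theory of spreading models and stable spaces [BS], [KM]. Products of triangular matrices enter as in the classical proof that $T$ is bounded on $S_p$ [GK]. The bases are of Babenko's type [Ba], and the almost linear growth of their conditionality is a known phenomenon (see [GW]). The plan was suggested by lower bounds for quantum ordered search [HNS] and by the catalysts of [BJY], although no result of those papers is used.

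Section 1 fixes notation and states two combinatorial lemmas, whose proofs are in the Appendix. Theorem 0.3 is proved in Section 2, and its consequences are drawn in Section 3.

## 1. Preliminaries

All matrices are finite, and they may be rectangular. For a matrix $x$ over $E$, let $\|x\|_{\infty,E}$ be its operator space norm. Its norm in $S_p[E]$ is
$$\|x\|_{p,E}=\inf\{\|\alpha\|_{2p}\|w\|_{\infty,E}\|\beta\|_{2p}:\ x=\alpha w\beta\},$$
where $\alpha,\beta$ are scalar matrices. Hence $\|\alpha x\beta\|_{p,E}\le\|\alpha\|\,\|x\|_{p,E}\|\beta\|$. With $p,q,\kappa$ as in Theorem 0.3(i), Hölder's inequality gives
$$\|\alpha x\beta\|_{p,E}\le\|\alpha\|_{1/\kappa}\|x\|_{q,E}\|\beta\|_{1/\kappa}.\tag{1.1}$$

We use the following facts from [P1].

- The $p$-th power of the norm is additive on block diagonal matrices.
- $S_p[S_p[E]]$ is identified with $S_p[E]$ over the product index set. In particular, $\|b\otimes x\|_{p,E}=\|b\|_p\|x\|_{p,E}$ for a scalar matrix $b$.
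- For $\ell_p$-sums of operator spaces, $S_p[\ell_p(\{E_j\})]=\ell_p(\{S_p[E_j]\})$.
- For matrices of a fixed size, $S_p[\,\cdot\,]$ respects subspaces and ultraproducts, and $S_p[E]^*=S_{p'}[E^*]$ under the entrywise pairing.
- $(S_{p_0}[E_0],S_{p_1}[E_1])_\theta=S_p[(E_0,E_1)_\theta]$, where $\frac1p=\frac{1-\theta}{p_0}+\frac\theta{p_1}$.

Thus the condition $t_p(E)\le K$ passes to subspaces and $\ell_p$-sums, and $t_{p'}(E^*)=t_p(E)$. The constant $K_p:=t_p(\mathbb C)$ is finite for $1<p<\infty$ [GK].

A matrix is *labelled* if each of its rows and columns carries a real number, repetitions being allowed. On such a matrix, $T$ keeps the entries whose row label does not exceed their column label. This map also has norm at most $t_p(E)$. Indeed, order the rows and columns together by label, putting rows first in case of a tie. Then $T$ becomes the usual projection, acting on a submatrix of a square matrix. We may always adjoin zero rows and columns with arbitrary labels.

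For $p\ge2$, a scalar block matrix satisfies
$$\|[x_{ij}]\|_p^2\le\sum_{i,j}\|x_{ij}\|_p^2,\tag{1.2}$$
by the triangle inequality in $S_{p/2}$. The inequality of [BKS] gives $\||X|-|Y|\|_p\le\|X^*X-Y^*Y\|_{p/2}^{1/2}$. So, after adjoining zero rows, polar decomposition provides a unitary $U$ with
$$\|X-UY\|_p\le\|X^*X-Y^*Y\|_{p/2}^{1/2}.\tag{1.3}$$

We also use *Ky Fan's lemma*. Let $\mathcal F$ be a convex cone of continuous convex functions on a compact convex set. If every $f\in\mathcal F$ takes a value $\le0$, then there is a point at which all $f\in\mathcal F$ are $\le0$.

An *array of size $N$* is a family $Z(a,t)$, $(a,t)\in A_N\times[N]$, of scalar matrices with a common shape and common labels. For an $E$-valued matrix $g$ on the same grid we write
$$Z*g=[Z(a,t)\otimes g(a,t)]_{a,t}.$$

If $s_1<\dots<s_{m-1}$ are points of $[N]$, the row with these *jumps* is $b(s)=1+\#\{j:s_j<s\}$. A *blocking from $N$ to $n$* is a family of $k$-element sets $I_{u,j}\subset[N]$, for $0\le u\le n$ and $1\le j\le m$, each lying to the left of the next in the lexicographic order of $(u,j)$.

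Given a blocking, put $I_t=I_{t-1,m}$ for $t\in[n]$. For $a\in A_n$ put $u_j(a)=\#\{t:a(t)\le j\}$, and let $R_a$ be the set of the $k^{m-1}$ rows with jumps $s_j\in I_{u_j(a),j}$. Then
$$b(s)=a(t)\qquad(b\in R_a,\ s\in I_t).\tag{1.4}$$
In particular, the sets $R_a$ are disjoint. A blocking with $k=1$ is a copy of the smaller grid inside the larger one.

The *blocked array* of $Z$ is
$$\widehat Z(a,t)=k^{-m/2}\,[Z(b,s)]_{b\in R_a,\,s\in I_t}.$$
It inherits its labels from $Z$, so $\widehat{TZ}=T\widehat Z$. By (1.2), for $p\ge2$,
$$\max\|\widehat Z(a,t)\|_p\le\max\|Z(b,s)\|_p.\tag{1.5}$$

The first lemma says that, for unrestricted coefficient spaces, matrices supported on different levels of the grid can be almost equal.

**Lemma 1.1.** *Let $1<p<\infty$ and $\varepsilon>0$. For every sufficiently large $n$ there are an operator space $F$ and $F$-valued matrices $h_1,\dots,h_m$ on the grid of size $n$ such that $h_i$ is supported on $\{(a,t):a(t)=i\}$ and*
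$$\|h_1\|_{p,F}=1,\qquad\|h_i-h_1\|_{p,F}\le\varepsilon.$$

The second gives a normal form for bounded arrays.

**Lemma 1.2.** *Let $p\ge4$, $n\ge m$, $r\ge1$ and $L,\varepsilon>0$. There is $N$ with the following property. If $Z^1,\dots,Z^r$ are arrays of size $N$ and of one shape, with $\|Z^j(a,t)\|_p\le L$, then there are a blocking from $N$ to $n$, unitaries $U_a,V_t$ and matrices $B_i^j$ such that $\|B_i^j\|_p\le L$ and*
$$\|\widehat Z^j(a,t)-U_aB^j_{a(t)}V_t\|_p\le\varepsilon\qquad(j\in[r],\ a\in A_n,\ t\in[n]).$$

The number $N$ does not depend on the shape of the matrices.

## 2. Weighted and multiplier estimates

Theorem 0.3 rests on four propositions. The first is the weighted estimate. For a function $\theta$ on $A_N\times\Lambda_m$, let $\theta_\zeta$ denote the diagonal matrix $\theta(\cdot,\zeta)$.

**Proposition 2.1.** *Assume the hypothesis of Theorem 0.3(i) and put $L=8Cm^{1-\kappa}$. For each $\zeta\in\Lambda_m$ let $x_\zeta$ be a matrix on the grid of size $N$, with values in a space $E_\zeta$ satisfying $t_p(E_\zeta)\le K$. Then there is $\theta:A_N\times\Lambda_m\to\{0,1\}$, with $\sum_\zeta\theta(a,\zeta)\ge|\Lambda_m|/2$ for every $a$, such that*
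$$\sum_\zeta\|\theta_\zeta M_{\chi_\zeta}x_\zeta\|_{p,E_\zeta}^p\le L^p\sum_\zeta\|x_\zeta\|_{p,E_\zeta}^p.\tag{2.1}$$

**Proof.** Let $\varepsilon_a,\varepsilon'_t$ be independent random signs on a finite probability space $\Omega$. Let $E$ be the $\ell_p$-sum of the spaces $L_p(\Omega;E_\zeta)$. Then $t_p(E)\le K$, and so $t_q(E)\le C$.

For $E$-valued matrices with rows indexed by $A_N\times\Lambda_m$ and columns by $[N]$, define
$$(Jy)(a,t)=\sum_\zeta\zeta^{a(t)}\,y((a,\zeta),t).$$
This map is the composition of three operations.

1. Multiply on the left by $1\otimes[\zeta^i]_{i\in[m],\,\zeta\in\Lambda_m}$, which has norm $\sqrt m$.
2. Keep the entries $((a,i),t)$ with $a(t)=i$. Since $a$ is monotone, this is the difference of two labelled truncations.
3. Add the $m$ rows belonging to each $a$. This is left multiplication by a matrix of norm $\sqrt m$.

Consequently
$$\|Jy\|_{q,E}\le2Cm\,\|y\|_{q,E}.\tag{2.2}$$

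Now let $y((a,\zeta),t)=\varepsilon_a\varepsilon'_t\,x_\zeta(a,t)$, placed in the summand of $E$ indexed by $\zeta$. Then $\|y\|_{p,E}^p=\sum_\zeta\|x_\zeta\|_{p,E_\zeta}^p$, and the left side of (2.1) equals $\|J(\theta y)\|_{p,E}^p$.

Choose a factorization $y=\alpha w\beta$ with $\|\alpha\|_{2p}=\|\beta\|_{2p}=1$ and $\|w\|_{\infty,E}\le2\|y\|_{p,E}$. We first make the weights diagonal. For any diagonal sign matrices $\delta,\delta'$ there is a complete isometry of $E$ taking $y$ to $\delta y\delta'$, namely a change of the random signs in each summand. Hence
$$y=(\delta\alpha)\,w_{\delta,\delta'}\,(\beta\delta'),\qquad\|w_{\delta,\delta'}\|_{\infty,E}=\|w\|_{\infty,E}.$$
Averaging over $\delta,\delta'$ gives $y=\mathbf a\,(\bigoplus w_{\delta,\delta'})\,\mathbf b$, where $\mathbf a\mathbf a^*$ and $\mathbf b^*\mathbf b$ are the diagonals of $\alpha\alpha^*$ and $\beta^*\beta$. Polar decomposition of $\mathbf a$ and $\mathbf b$ now gives
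$$y=\rho^{1/2p}\,w'\,\sigma^{1/2p},\qquad\|w'\|_{\infty,E}\le2\|y\|_{p,E},$$
where $\rho,\sigma$ are non-negative diagonal matrices of trace at most $1$.

Put $\bar\rho(a)=\sum_\zeta\rho(a,\zeta)$. Let $\theta(a,\zeta)=1$ exactly when $\rho(a,\zeta)\le2\bar\rho(a)/|\Lambda_m|$. For each $a$ this holds for at least half of the $\zeta$. With the convention $0/0=0$,
$$\theta y=\bar\rho^{\,\kappa}y'\sigma^\kappa,\qquad\text{where}\quad y'=\theta\,(\rho/\bar\rho)^\kappa\,\rho^{1/2q}\,w'\,\sigma^{1/2q}.$$
Since $|\Lambda_m|\ge m/2$, we have $\|y'\|_{q,E}\le2(4/m)^\kappa\|y\|_{p,E}$.

The weights $\bar\rho$ and $\sigma$ depend only on $a$ and on $t$ respectively, so they pass through $J$. By (1.1) and (2.2),
$$\|J(\theta y)\|_{p,E}=\|\bar\rho^{\,\kappa}(Jy')\sigma^\kappa\|_{p,E}\le\|Jy'\|_{q,E}\le8Cm^{1-\kappa}\|y\|_{p,E}.\qquad\square$$

We turn to lower bounds. The next proposition converts an estimate for the spaces with $t_p(E)\le K$ into an inequality valid for all operator spaces.

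**Proposition 2.2.** *Let $K\ge2K_p$ and $L>\|\varphi\|_{p,K}$. For every $N$ there is an array $Z$ of size $N$, with $\|Z(a,t)\|_p\le L$, such that*
$$\|M_\varphi g\|_{p,E}^p+K^p\|Z*g\|_{p,E}^p\le L^p\|g\|_{p,E}^p+\|(TZ)*g\|_{p,E}^p\tag{2.3}$$
*for every operator space $E$ and every $E$-valued matrix $g$ on the grid. If an array satisfies (2.3), so does each of its blocked arrays.*

**Proof.** Let $V$ be the vector space with basis $\{e(a,t)\}$ indexed by the grid, and let $e$ be the $V$-valued matrix $[e(a,t)]$. Each $g$ defines a linear map $V\to E$ by $e(a,t)\mapsto g(a,t)$. For a matrix $z$ over $V$, let $\nu_g(z)$ be the $p$-th power of the norm of its image in $S_p[E]$.

Let $\mathcal C$ be the set of all the functions $\nu_g$ with $\sum\|g(a,t)\|_E^p=1$, where $E$ is arbitrary. Taking $\ell_p$-sums shows that $\mathcal C$ is convex. It is pointwise bounded, and taking ultraproducts shows that it is pointwise closed. Hence it is compact.

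Consider the continuous affine functions
$$f(\nu)=L^p\nu(e)-\nu(M_\varphi e),\qquad f_z(\nu)=\nu(Tz)-K^p\nu(z),$$
where $z$ runs over the square matrices over $V$. Block diagonal sums show that the $f_z$ form a convex cone. If $f_z(\nu_g)\le0$ for all $z$, then the span of the entries of $g$ has $t_p\le K$, and so $f(\nu_g)>0$.

By Ky Fan's lemma, some $\lambda f+f_z$ with $\lambda\ge0$ is strictly positive on all of $\mathcal C$. Taking $E=\mathbb C$ shows that $\lambda\ne0$, so we may assume $\lambda=1$. By homogeneity, $f(\nu_g)+f_z(\nu_g)\ge0$ for every $g$.

Write $z=\sum Z(a,t)\otimes e(a,t)$. Apply the last inequality to the $S_p[E]$-valued matrix with entries $e_{at}\otimes g(a,t)$, where the $e_{at}$ are matrix units. The result is (2.3). For scalar $g$ with a single non-zero entry, (2.3) gives $(K^p-K_p^p)\|Z(a,t)\|_p^p\le L^p$. Hence $\|Z(a,t)\|_p\le L$.

Finally, take a blocking and a matrix $g$ on the smaller grid. Let $\tilde g$ equal $k^{-m/2}g(a,t)$ on $R_a\times I_t$ and zero elsewhere. By (1.4), $\tilde g$ and $M_\varphi\tilde g$ have the same norms as $g$ and $M_\varphi g$. Up to zero rows and columns, $Z*\tilde g=\widehat Z*g$, and the same holds for $TZ$. So (2.3) passes to $\widehat Z$. $\square$

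Fix a basis $v_1,\dots,v_m$ of the Hilbert space $\mathbb C^m$, written as column vectors. For $0\le i<m$ let $P_i$ be the projection which fixes $v_j$ for $j>i$ and annihilates $v_j$ for $j\le i$. Put $\gamma=\max_i\|P_i\|$. For a tuple $B=(B_1,\dots,B_m)$ of matrices of one shape, put
$$\|B\|_v=\Big\|\sum_jB_j\otimes v_j\Big\|_p.$$
We show that $T$ acts boundedly on normal forms in this norm, with a bound that does not involve $m$.

**Proposition 2.3.** *Let $p\ge4$, $n\ge m$ and $L,\varepsilon>0$. There is $N$ with the following property. Let $Y(a,t)=U_aB_{a(t)}V_t$ be an array of size $N$, where $U_a,V_t$ are unitary and $\|B_j\|_p\le L$. Then there are a blocking from $N$ to $n$, unitaries $U'_a,V'_t$ and a tuple $W$ such that*
$$\|T\widehat Y(a,t)-U'_aW_{a(t)}V'_t\|_p\le\varepsilon,\qquad\|W\|_v\le(1+2\gamma)K_p\|B\|_v+\varepsilon.$$

**Proof.** Put $X^j(a,t)=U_aB_jV_t$ for $j\in[m]$. Apply Lemma 1.2, with accuracy $\eta$, to the $2m$ arrays $X^j$ and $TX^j$. We obtain
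$$\widehat X^j(a,t)\approx U'_aC^j_{a(t)}V'_t,\qquad T\widehat X^j(a,t)\approx U'_aW^j_{a(t)}V'_t.\tag{2.4}$$
Here $\approx$ denotes equality up to an error which tends to $0$ with $\eta$, uniformly in $Y$. Errors are measured in $S_p$, or in $S_{p/2}$ for products of two matrices.

Since $\widehat Y(a,t)=\widehat X^{a(t)}(a,t)$, the first assertion holds with $W_j=W_j^j$. It remains to estimate $\|W\|_v$.

By the definition of blocking, $\widehat X^j(a,t)=\widehat U_aB_j\widehat V_t$, where $\widehat U_a$ and $\widehat V_t^*$ are isometries. Evaluating (2.4) on the constant row $a\equiv i$ therefore gives
$$\Big\|\sum_jW_i^j\otimes v_j\Big\|_p\approx\Big\|T\Big(\sum_j\widehat X^j(a,1)\otimes v_j\Big)\Big\|_p\le K_p\|B\|_v.\tag{2.5}$$

It also follows that $\widehat X^j(a,1)^*\widehat X^j(a,2)$ does not depend on $a$. Every pair $i\le l$ occurs as $(a(1),a(2))$, so $(C_i^j)^*C_l^j\approx(C_1^j)^*C_1^j$ for $i\le l$. Taking adjoints gives the same for $i\ge l$. Expanding $|C_i^j-C_l^j|^2$, we find
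$$C_i^j\approx C_l^j\qquad(i,l\in[m]).\tag{2.6}$$

Put $D_i^j=W_{i+1}^j-W_i^j$ for $1\le i<m$. We claim that
$$(D_i^j)^*D_l^{j'}\approx0\qquad(i\ne l).\tag{2.7}$$
We may assume $i<l$. Choose four rows $a_{\sigma\tau}$, with $\sigma,\tau\in\{0,1\}$, such that $a_{\sigma\tau}(1)=i+\sigma$ and $a_{\sigma\tau}(2)=l+\tau$. Write $T^\perp=1-T$ and set
$$G=\sum_{\sigma,\tau}(-1)^{\sigma+\tau}\big(T^\perp\widehat X^j(a_{\sigma\tau},1)\big)^*\,T\widehat X^{j'}(a_{\sigma\tau},2),$$
$$G'=\sum_{\sigma,\tau}(-1)^{\sigma+\tau}\big(T\widehat X^j(a_{\sigma\tau},1)\big)^*\,T^\perp\widehat X^{j'}(a_{\sigma\tau},2).$$
The rows and columns of $G$ and $G'$ carry the column labels of the array. Every summand of $G$ is strictly upper triangular, and every summand of $G'$ is strictly lower triangular. Hence $G=T(G-G')$. On the other hand, (2.4) and (2.6) give
$$G\approx-(V'_1)^*(D_i^j)^*D_l^{j'}V'_2\approx G'.$$
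Since $T$ is bounded on $S_{p/2}$, we conclude that $G\approx0$. This proves (2.7).

Let $\Delta_i=\sum_jD_i^j\otimes v_j$. The identity $W_j^j=W_1^j+\sum_{i<j}D_i^j$ gives
$$\sum_jW_j^j\otimes v_j=\sum_jW_1^j\otimes v_j+\sum_{i=1}^{m-1}(1\otimes P_i)\Delta_i.\tag{2.8}$$
Using (2.7) twice to discard cross terms, we get
$$\begin{aligned}\Big\|\sum_i(1\otimes P_i)\Delta_i\Big\|_p^2&\approx\Big\|\sum_i\Delta_i^*(1\otimes P_i^*P_i)\Delta_i\Big\|_{p/2}\\&\le\gamma^2\Big\|\sum_i\Delta_i^*\Delta_i\Big\|_{p/2}\approx\gamma^2\Big\|\sum_i\Delta_i\Big\|_p^2.\end{aligned}$$
Finally, $\sum_i\Delta_i=\sum_j(W_m^j-W_1^j)\otimes v_j$. So (2.5) and (2.8) give the second assertion when $\eta$ is small enough. $\square$

**Proposition 2.4.** *Let $p\ge4$ and $K\ge(1+2\gamma)K_p$. Then, for every $\varphi:[m]\to\mathbb C$,*
$$\Big\|\sum_i\varphi(i)v_i\Big\|\le\|\varphi\|_{p,K}\,\Big\|\sum_iv_i\Big\|.$$

**Proof.** Fix $L>\|\varphi\|_{p,K}$ and $\varepsilon>0$. Take $n\ge m$, $F$ and $h_1,\dots,h_m$ from Lemma 1.1. Put
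$$g=\sum_iv_i\otimes h_i,$$
regarded as a matrix on the grid of size $n$ with values in $E=S_p[F]$.

For any tuple $B$, the matrix $[B_{a(t)}\otimes g(a,t)]$ equals $\sum_iB_i\otimes v_i\otimes h_i$. Replacing each $h_i$ by $h_1$, we see that
$$\Big|\,\|[B_{a(t)}\otimes g(a,t)]\|_{p,E}-\|B\|_v\,\Big|\le\varepsilon\sum_i\|B_i\|_p\|v_i\|.\tag{2.9}$$
The same holds with $U_aB_{a(t)}V_t$ in place of $B_{a(t)}$ whenever $U_a$ and $V_t^*$ are isometries.

Now let $0<\eta<1$. Let $N_1\ge m$ be given by Proposition 2.3 for $n$, $L$ and accuracy $\eta$. Let $N$ be given by Lemma 1.2 for target size $N_1$, one array, the bound $L$ and accuracy $\eta$. Take the array $Z$ of size $N$ from Proposition 2.2.

A first blocking brings $Z$ entrywise within $\eta$ of an array $Y(a,t)=U_aB_{a(t)}V_t$, with $\|B_i\|_p\le L$. Apply next the blocking which Proposition 2.3 provides for $Y$, and let $Z'$ be the twice blocked array. It satisfies (2.3). By (1.5),
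$$\|Z'(a,t)-\widehat U_aB_{a(t)}\widehat V_t\|_p\le\eta,\qquad\|TZ'(a,t)-U'_aW_{a(t)}V'_t\|_p\le(K_p+1)\eta.$$
Moreover $\|W\|_v\le K\|B\|_v+\eta$ and $\|W_i\|_p\le K_pL+1$.

Apply (2.3) to $Z'$ and $g$, and evaluate its four terms by (2.9). Since $g$ was chosen before $\eta$, we obtain
$$\Big\|\sum_i\varphi(i)v_i\Big\|^p+K^p\|B\|_v^p\le L^p\Big\|\sum_iv_i\Big\|^p+\|W\|_v^p+O(\varepsilon)+O_\varepsilon(\eta).$$
The constant in $O(\varepsilon)$ depends only on $p,K,L,\varphi$ and the basis. Up to $O(\eta)$, the term $\|W\|_v^p$ is absorbed by $K^p\|B\|_v^p$. Let $\eta\to0$, then $\varepsilon\to0$, and then $L\downarrow\|\varphi\|_{p,K}$. $\square$

**Proof of Theorem 0.3(i).** Fix $N$. Let $\Theta$ be the compact convex set of functions $\theta:A_N\times\Lambda_m\to[0,1]$ with $\sum_\zeta\theta(a,\zeta)\ge|\Lambda_m|/2$ for all $a$.

For each family $(E_\zeta,x_\zeta)$, the left side of (2.1) minus the right side is a continuous convex function on $\Theta$. Taking $\ell_p$-sums shows that these functions form a convex cone. By Proposition 2.1 and Ky Fan's lemma, a single $\theta\in\Theta$ satisfies (2.1) for all families. In particular, each $\theta_\zeta M_{\chi_\zeta}$ has norm at most $L=8Cm^{1-\kappa}$ on $S_p[E]$ whenever $t_p(E)\le K$.

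Colour each row $a$ by some $\zeta$ with $\theta(a,\zeta)\ge\frac12$. This colours the $(m-1)$-element sets of jumps. Given $n$, if $N$ is large enough, Ramsey's theorem provides a copy of the grid of size $n$ whose rows all have one colour $\zeta$. On that grid $M_{\chi_\zeta}$ has norm at most $2L$.

Some $\zeta$ occurs for infinitely many $n$, and each grid contains the smaller ones. For this $\zeta$ we have $\|\chi_\zeta\|_{p,K}\le2L$. $\square$

**Proof of Theorem 0.3(ii).** Suppose first that $p\ge4$. On the unit circle consider the weight
$$w(z)=|1-z|^{s}\,|1-\zeta z|^{-s}.$$
Since $s<1$ and $|1-\zeta|\ge\sqrt2$, this is an $A_2$ weight, with a constant bounded in terms of $s$ alone. So the Riesz projection is bounded on $L_2(w)$, uniformly in $\zeta$ [HMW]. The vectors $v_j=z^j$, $j\in[m]$, therefore form a basis of their span in $L_2(w)$ with $\gamma\le\gamma(s)$.

Let $d(z)=\sum_{j=1}^mz^j$. Then $|d(z)|\le\min(m,2/|1-z|)$, and $|d(z)|\ge m/2$ when $|1-z|\le1/m$. Consequently
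$$\Big\|\sum_jv_j\Big\|^2=\int|d(z)|^2w\le C_s\,m^{1-s},\qquad\Big\|\sum_j\zeta^jv_j\Big\|^2=\int|d(\zeta z)|^2w\ge c_s\,m^{1+s}.$$
Proposition 2.4 gives the assertion with $K=(1+2\gamma(s))K_p$.

For general $p$, choose $r\ge4$ with $r'<p<r$. It suffices to prove that
$$\|\varphi\|_{p,K}\ge\|\varphi\|_{r,K}.\tag{2.10}$$
Let $t_r(E)\le K$. Let $x$ and $\psi$ be matrices on a grid with $\|x\|_{r,E}\le1$ and $\|\psi\|_{r',E^*}\le1$. By a small perturbation we may assume that none of their entries is zero. Put $\Gamma(a,t)=\langle x(a,t),\psi(a,t)\rangle$.

Take $V$ and $e$ as in Proposition 2.2, and random signs as in Proposition 2.1. The injective maps
$$e(a,t)\mapsto\varepsilon_a\varepsilon'_t\,x(a,t)\in L_r(\Omega;E),\qquad e(a,t)\mapsto\varepsilon_a\varepsilon'_t\,\psi(a,t)\in L_{r'}(\Omega;E^*)$$
define two operator space structures $E_0,E_1$ on $V$. They satisfy $t_r(E_0)\le K$ and $t_{r'}(E_1)\le K$. The matrix $e$ has norm at most $1$ in both $S_r[E_0]$ and $S_{r'}[E_1]$.

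For a $V$-valued matrix $y$ on the grid, let $y_{at}$ be the coefficient of $e(a,t)$ in $y(a,t)$, and put $\ell(y)=\sum\Gamma(a,t)\,y_{at}$. On $S_r[E_0]$ this functional is the pairing with $[\varepsilon_a\varepsilon'_t\psi(a,t)]$. On $S_{r'}[E_1]$ it is the pairing with $[\varepsilon_a\varepsilon'_tx(a,t)]$. So it has norm at most $1$ on both spaces.

Let $E_\theta=(E_0,E_1)_\theta$, where $\frac1p=\frac{1-\theta}r+\frac\theta{r'}$. By interpolation, $t_p(E_\theta)\le K$, and both $e$ and $\ell$ have norm at most $1$ for $S_p[E_\theta]$. Hence
$$|\langle M_\varphi x,\psi\rangle|=|\ell(M_\varphi e)|\le\|\varphi\|_{p,K}.$$
This proves (2.10). $\square$

## 3. Applications

We first pass from triangular truncation to martingales.

**Proof of Proposition 0.2.** To see that (a) implies (b), tensor a commutative filtration with a matrix algebra.

By [Bu] and [Bo], a Banach space $X$ is UMD if and only if the Riesz projection $R$ is bounded on $L_p(\mathbb T;X)$. Applying $R$ to the function $z\mapsto[z^{k-j}x_{jk}]$ shows that (b) implies (c).

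Assume (c). Let $f$ be a trigonometric polynomial whose coefficients are finite matrices over $E$. Put $C_n(f)=\sum_lu^l\otimes\hat f(l)$, where $u=\sum_je_{j,j+1}$ is the cyclic shift of order $n$. Diagonalizing $u$ gives
$$\|C_n(f)\|_{p,E}^p=\sum_{\omega^n=1}\|f(\omega)\|_{p,E}^p.$$
With labels taken from the first factor, $TC_n(f)-C_n(Rf)$ has a bounded number of non-zero entries, each of bounded norm. Dividing by $n^{1/p}$ and letting $n\to\infty$, we get $\|Rf\|\le t_p(E)\|f\|$. So (b) holds.

Assume (b), and consider first a filtration $(\mathcal M_k)$ of a matrix algebra $M_n$. Let $G_k$ be the unitary group of the commutant of $\mathcal M_k$. The conditional expectation onto $\mathcal M_k$ is $x\mapsto\int_{G_k}uxu^*\,du$. Associate to $x$ the function $u\mapsto uxu^*$ on $U(n)$, whose values all have the norm of $x$. This turns a martingale for $(\mathcal M_k)$ into an ordinary $S_p[E]$-valued martingale for the increasing $\sigma$-algebras of right $G_k$-invariant sets. So the inequality of Definition 0.1 holds with the UMD constant of $S_p[E]$.

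A finite-dimensional algebra embeds in a matrix algebra, with the trace preserved, when the weights of its trace are rational. Arbitrary weights follow by continuity.

In the general case each $\mathcal M_k$ is injective, hence hyperfinite [Co]. Choose successively finite-dimensional algebras $\mathcal A_k$ with $\mathcal A_{k-1}\subset\mathcal A_k\subset\mathcal M_k$, such that the conditional expectation of $d_k$ onto $\mathcal A_k$ is close to $d_k$. These expectations are martingale differences for $(\mathcal A_k)$, and (a) follows by approximation. $\square$

**Proof of Corollary 0.4.** Let $p<q$. Choose $s\in(1-\kappa,1)$, and take $K$ from Theorem 0.3(ii). For large $m$, part (ii) contradicts the conclusion of part (i), whatever the value of $C$. Hence there are operator spaces $E_j$ with
$$t_p(E_j)\le K,\qquad t_q(E_j)>j.$$
Passing to subspaces, we may take them finite-dimensional. If $p>q$, we obtain such a sequence by taking the duals of the spaces for $p'<q'$.

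The $\ell_p$-sum $E$ of the $E_j$ is separable, and it satisfies $t_p(E)\le K$ and $t_q(E)=\infty$. Proposition 0.2 completes the proof. $\square$

The scalar commutator estimate for the absolute value [Da], [DDPS], which underlies [CPS], holds for all $1<p<\infty$. With operator space coefficients it too depends on the exponent.

**Corollary 3.1.** *Let $p,q\in(1,\infty)$ be distinct. There are an operator space $E$ and a constant $C$ such that*
$$\|[\,|D|,y]\|_{p,E}\le C\,\|[D,y]\|_{p,E}$$
*for all self-adjoint scalar matrices $D$ and all matrices $y$ over $E$, while no such estimate holds with $q$ in place of $p$.*

**Proof.** By Corollary 0.4 it suffices to show that, for any exponent $r$, the estimate is equivalent to $t_r(E)<\infty$.

Diagonalize $D$ and separate its non-negative and negative eigenvalues. On the two diagonal blocks the commutators agree up to sign. On the other two they are related, up to sign, by the Schur multiplier
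$$\frac{\lambda-\mu}{\lambda+\mu}=\int_0^\infty\big(1-2\cdot\mathbf 1_{\{\lambda\le u\mu\}}\big)\frac{du}{(1+u)^2},$$
where $\lambda,\mu$ are the moduli of the eigenvalues. This multiplier has norm at most $1+2t_r(E)$.

Conversely, take $\lambda_j=M^{2j}$ and $\mu_k=M^{2k+1}$. As $M\to\infty$ the multiplier tends to $1-2T$. $\square$

**Remarks 3.2.** By interpolation, the exponents $r$ for which a given space is $\mathrm{OUMD}_r$ form an interval. A direct sum of two spaces from Corollary 0.4 shows that this interval can contain a prescribed $p$ and be arbitrarily short. We do not know whether it can be a single point, since our constant $K$ grows as $q\to p$.

The examples come from a separation argument and are not explicit. The proof says nothing about the admissible exponents of particular classical operator spaces.

## Appendix

Here we prove the two lemmas of Section 1.

**Proof of Lemma 1.1.** Let $\|\cdot\|_M$ be the norm of a scalar matrix as a Schur multiplier for the operator norm. Its dual norm $\|\Gamma\|_*$ is the infimum of $\|H\|$ over the factorizations $\Gamma=\mu^{1/2}H\nu^{1/2}$, where $\mu,\nu$ are strictly positive diagonal matrices of trace $1$ (see [P3], Chapter 5).

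Put $\delta=\varepsilon/m$. We claim that, for large $n$, there are scalar matrices $\Gamma_i$ supported on $\{a(t)=i\}$ such that
$$\sum_{a,t}\Gamma_1(a,t)=1,\qquad\sum_{i\ge2}\|\Gamma_1-\Gamma_i\|_*<\delta.\tag{A.1}$$

Suppose not. Then the Hahn–Banach theorem gives matrices $\Phi_2,\dots,\Phi_m$, with $\|\Phi_i\|_M\le1/\delta$, such that
$$\sum_{a,t}\Gamma_1(a,t)=\sum_{i\ge2}\langle\Phi_i,\Gamma_1-\Gamma_i\rangle$$
for all $\Gamma_1,\dots,\Gamma_m$ with the stated supports. This means that
$$\Phi_i=0\ \text{ on }\{a(t)=i\},\qquad\sum_{i\ge2}\Phi_i=1\ \text{ on }\{a(t)=1\}.\tag{A.2}$$

An $m$-element subset of $[n]$ can be read as a column and a set of jumps in $m$ ways. Colour it by the corresponding values of the $\Phi_i$, rounded to accuracy $l^{-2}$. If $n$ is large in terms of $l$, $m$ and $\delta$, Ramsey's theorem gives a copy of the grid of size $l$ on which $|\Phi_i(a,t)-\phi_i(a(t))|\le l^{-2}$, for some functions $\phi_i$ on $[m]$.

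The rows with values in $\{j,j+1\}$ show that the $l\times l$ matrix
$$\big[\phi_i(j)+(\phi_i(j+1)-\phi_i(j))\mathbf 1_{\{u\le t\}}\big]_{u,t}$$
has multiplier norm at most $1+1/\delta$. The matrix $[\mathbf 1_{\{u\le t\}}]$ has multiplier norm of order $\log l$ [KP]. Hence $\phi_i(j+1)-\phi_i(j)=O(1/\log l)$ for all $i$ and $j$. For large $l$ this contradicts (A.2), and the claim follows.

Factorize each $\Gamma_1-\Gamma_i$, and let $\mu,\nu$ be the averages of the resulting diagonal matrices. Then $H_i=\mu^{-1/2}\Gamma_i\nu^{-1/2}$ satisfies $\|H_i-H_1\|\le m\delta=\varepsilon$.

Let $F$ be the operator space of scalar matrices on the grid, with matrix units $e_{at}$, and put
$$h_i=\mu^{1/2p}\,[H_i(a,t)\,e_{at}]\,\nu^{1/2p}.$$
Since $\|[H(a,t)e_{at}]\|_{\infty,F}=\|H\|$, we have $\|h_i-h_1\|_{p,F}\le\varepsilon$.

The matrix $[e_{at}^*]$ of coordinate functionals represents the identity map of $F$, so $\|[e_{at}^*]\|_{\infty,F^*}=1$. Pairing $h_1$ with $\mu^{1/2p'}[e_{at}^*]\nu^{1/2p'}$ and using (A.1) gives $\|h_1\|_{p,F}\ge1$. It remains to divide all the $h_i$ by $\|h_1\|_{p,F}$. $\square$

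For Lemma 1.2 we need a Ramsey form of the Banach–Saks property.

**Lemma A.1.** *Let $p\ge4$, $\eta>0$ and $k>16p/\eta^2$. For all $d,e,M$ there is $N$ with the following property. Given $e$ functions $f$ from the subsets of $[N]$ to the unit ball of $S_{p/2}$, there is an $M$-element set $S\subset[N]$ such that each $f$ satisfies*
$$\Big\|\frac1k\sum_{s\in I}f(H\cup\{s\})-\frac1k\sum_{s\in I'}f(H\cup\{s\})\Big\|_{p/2}\le\eta.\tag{A.3}$$
*Here $I,I'$ are any $k$-element subsets of $S$ with $\max I<\min I'$, and $H\subset S$ is any set of at most $d$ points disjoint from $[\min I,\max I']$.*

**Proof.** We first show that every sufficiently long sequence in the unit ball has a subsequence of length $2k$ whose two halves have averages within $\eta$ of each other. Otherwise an ultrapower of $S_{p/2}$ contains an infinite sequence in its unit ball for which all such distances are at least $\eta$.

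By [BCL], this ultrapower satisfies
$$\|x+u\|^2+\|x-u\|^2\le2\|x\|^2+(p-2)\|u\|^2.$$
In particular it is reflexive. So a subsequence has the form $x_0+u_n$, with $u_n\to0$ weakly and $\|u_n\|\le2$. Since $\liminf\|x-u_n\|\ge\|x\|$, we get $\limsup\|x+u_n\|^2<\|x\|^2+4p$ for every $x$.

Thus we can choose $k$ of the $u_n$, arbitrarily far out, whose sum has norm at most $2\sqrt{pk}$. Two successive choices have averages within $4\sqrt{p/k}<\eta$ of each other, a contradiction.

Now fix $f$, and fix the numbers of points of $H$ below $I$ and above $I'$. Colour the set $H\cup I\cup I'$ according to whether (A.3) holds. There are finitely many such colourings, and Ramsey's theorem gives a large set which is homogeneous for all of them. By the first part of the proof, (A.3) holds at least once on that set for each colouring. So it always holds there. $\square$

**Proof of Lemma 1.2.** We may assume $L=1$. For rows $b,b'$ given by their jumps, consider the products
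$$Z^j(b,s)Z^{j'}(b',s)^*\qquad\text{and}\qquad Z^j(b,s)^*Z^{j'}(b,s').$$
Each involves at most $2m$ points of $[N]$. It is a function of the set of these points once we fix $j$, $j'$ and the role of each point according to its rank. The number of functions obtained in this way depends only on $m$ and $r$.

Apply Lemma A.1 to these functions with $M=(n+1)mk$, and cut $S$ into consecutive $k$-element sets. This defines a blocking. Below, $\approx$ denotes equality up to an error which tends to $0$ with $\eta$ and is independent of $k$ and of the arrays.

We claim that
$$\widehat Z^j(a,t)\widehat Z^{j'}(a',t)^*\approx\widehat Z^j(a,t')\widehat Z^{j'}(a',t')^*\quad\text{if }a(t)=a(t'),\ a'(t)=a'(t'),\tag{A.4}$$
$$\widehat Z^j(a,t)^*\widehat Z^{j'}(a,t')\approx\widehat Z^j(a',t)^*\widehat Z^{j'}(a',t')\quad\text{if }a(t)=a'(t),\ a(t')=a'(t').\tag{A.5}$$

The left side of (A.4) is $k^{-(m-1)}$ times the block matrix, indexed by $R_a\times R_{a'}$, with entries $\frac1k\sum_{s\in I_t}Z^j(b,s)Z^{j'}(b',s)^*$. No jump of $b$ or $b'$ lies between $I_t$ and $I_{t'}$. By (A.3), replacing $t$ by $t'$ changes each entry by at most $\eta$. Since $p/2\ge2$, (1.2) bounds the total change by $\eta$.

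The left side of (A.5) is $k^{-1}$ times the block matrix, indexed by $I_t\times I_{t'}$, whose entries are the averages of $Z^j(b,s)^*Z^{j'}(b,s')$ over $b\in R_a$. For $i=1,\dots,m-1$ in turn, move the $i$-th jump to the block $I_{\min(u_i(a),u_i(a')),\,i}$. No move crosses another jump, or $s$, or $s'$. So each move changes the average by at most $\eta$. Starting from $a'$ leads to the same configuration, and (1.2) bounds the error in (A.5) by $2m\eta$. This proves the claim.

*The unitaries $V_t$.* Let $\mathbf Z(a,t)$ be the column with entries $\widehat Z^j(a,t)$, $j\in[r]$, and let $\mathbf i$ denote the constant row with value $i$. Apply (A.4) to all pairs of constant rows. The adjoint form of (1.3), applied to the column $(\mathbf Z(\mathbf i,t))_{i\in[m]}$, gives unitaries $V_t$ such that
$$\mathbf Z(\mathbf i,t)\approx\mathbf Z(\mathbf i,1)V_t\qquad\text{for all }i.$$
Multiplying all the entries in column $t$ on the right by $V_t^*$ preserves (A.4) and (A.5). So we may assume $V_t=1$.

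Suppose that $a(t)=a(t')=i$. Put $X=\mathbf Z(a,t)$, $X'=\mathbf Z(a,t')$ and $Y=\mathbf Z(\mathbf i,1)$. By (A.4), $(X-X')Y^*\approx0$. By (A.5), $X^*X\approx Y^*Y\approx X'^*X'$. Hence (1.3) gives unitaries $U,U'$ with $X\approx UY$ and $X'\approx U'Y$. It follows that
$$(X-X')(X-X')^*\approx(X-X')Y^*(U-U')^*\approx0.$$
We have shown that
$$\widehat Z^j(a,t)\approx\widehat Z^j(a,t')\qquad\text{whenever }a(t)=a(t').\tag{A.6}$$

*The unitaries $U_a$.* Let $t\le t'$, $a(t)=i$ and $a(t')=l$. Let $a'$ equal $i$ on $[1,t]$ and $l$ on $(t,n]$. By (A.5) and (A.6),
$$\widehat Z^j(a,t)^*\widehat Z^{j'}(a,t')\approx\widehat Z^j(a',1)^*\widehat Z^{j'}(a',n).$$
By (A.5) again, the right side depends only on $i,l,j,j'$, up to a small error.

Since $n\ge m$, there is a surjective row $a_0\in A_n$. Choose $t_i$ with $a_0(t_i)=i$, and put $B_i^j=\widehat Z^j(a_0,t_i)$. Then $\|B_i^j\|_p\le1$ by (1.5), and for all $a,t,t',j,j'$,
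$$\widehat Z^j(a,t)^*\widehat Z^{j'}(a,t')\approx(B^j_{a(t)})^*B^{j'}_{a(t')}.$$
For each $a$, apply (1.3) to the block rows $[\widehat Z^j(a,t)]_{j,t}$ and $[B^j_{a(t)}]_{j,t}$. This gives a unitary $U_a$ with $\widehat Z^j(a,t)\approx U_aB^j_{a(t)}$ for all $j$ and $t$. Taking $\eta$ small enough proves the lemma. $\square$
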